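\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\smallskip\noindent{\sl Proof: }}
\newcommand{\eop}{\hfill$\Box$}

\begin{document}

\title[Symmetry and periodicity for overdetermined problems]
{Symmetry and periodicity for overdetermined elliptic problems in unbounded planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^2$ be an unbounded domain lying in a strip, and let $u$ be a Lipschitz solution of $-\operatorname{div}(g(|\nabla u|)|\nabla u|^{-1}\nabla u)=f(u)$, $u>0$ in $\Omega$, with $u=0$ and $|\nabla u|=\lambda>0$ on $\partial\Omega$. The operator is nondegenerate and $f$ is nonincreasing; for the Laplacian it suffices that $f(t)/t$ is nonincreasing. We prove that $\Omega$ is a straight strip or a periodic domain of Delaunay type, and that one real number determines it. For Serrin's equation $-\Delta u=1$ and for $-\Delta u=\beta u$ it follows that these are the only domains of finite topology with two ends. We also prove that every end of a domain of finite topology approaches one of them. This is a planar counterpart of the theorem of Korevaar, Kusner and Solomon. The proof studies nodal domains by means of a hodograph transformation.

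\bigskip
\textsl{Key words:} overdetermined boundary value problem, unbounded domain, Delaunay domain, periodicity, nodal domain

\textsl{2020 Mathematics Subject Classification:} 35N25, 35B06, 35B10, 35J62, 35R35
\end{abstract}

\maketitle

\section{Introduction}

Serrin \cite{Se} showed that a bounded domain is a ball if it supports a positive solution of a rotation invariant elliptic equation with zero Dirichlet data and constant Neumann data. This corresponds to Alexandrov's theorem on closed surfaces of constant mean curvature. For noncompact surfaces the basic result is due to Korevaar, Kusner and Solomon \cite{KKS}:

\head{Theorem A.} {\sl Let $\Sigma\subset\R^3$ be a connected, noncompact, properly embedded surface of constant nonzero mean curvature and finite topology. Then every end of $\Sigma$ is asymptotic to a Delaunay surface, that is, to a cylinder or an unduloid. If $\Sigma$ has two ends, it is a Delaunay surface.}

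\medskip
As far as we know, no counterpart of Theorem A has been proved for overdetermined problems, even for $-\Delta u=1$ in the plane. We recall what is known.

In bounded domains, Serrin's theorem has been extended very far. Brock \cite{Br} reached degenerate operators, continuous nonlinearities and rough boundaries by continuous Steiner symmetrization; for recent progress on rough domains see \cite{FZ}. The study of unbounded domains goes back to Berestycki, Caffarelli and Nirenberg \cite{BCN}. One line of work has produced periodic examples, by bifurcation from a cylinder \cite{Si}, \cite{SS}, \cite{FMW}, \cite{RSW}, or from Delaunay surfaces \cite{DPW}. For constant $f$ in the plane, Cerezo, Fern\'andez and Mira \cite{CFM} constructed a family of periodic domains joining the strip to a chain of discs. A second line concerns rigidity. Large classes of planar domains carrying harmonic solutions are classified in \cite{KLT} and \cite{Tr}. Ros, Ruiz and Sicbaldi \cite{RRS} showed that a planar domain with connected unbounded boundary, carrying a bounded solution, is a half-plane. Closest to our subject is the paper of Ros and Sicbaldi \cite{RS}. They proved, for $f(t)\ge\beta t$, that a planar domain with two ends lies in a strip and has an axis of symmetry.

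For surfaces, rotational symmetry settles the matter, since it leads to an ordinary differential equation. For an overdetermined problem it leads to a free boundary problem in two variables, and there is no evident reason for periodicity. Indeed, some elliptic equations have positive solutions which are radial in all variables but one and only quasiperiodic in the last \cite{PV}. Our purpose is to supply the missing step in the plane. We show that a symmetric solution is determined by its value and its derivative at one point of the axis.

Points of $\R^2$ are written $P=(x,y)$. Throughout, $g$ is a smooth odd function on $\R$ with $g'>0$, the function $f$ is locally Lipschitz on $[0,+\infty)$, and $\lambda>0$. We put
$$
F(t):=\int_0^tf,\qquad G(t):=\int_0^tg,\qquad H(t):=tg(t)-G(t),
$$
and consider the problem
\begin{eqnarray}
\label{eq}
&&-\operatorname{div}\Big(g(|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)=f(u),\quad u>0\quad\mbox{in }\Omega,\\
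\label{bc}
&&u=0,\quad|\nabla u|=\lambda\quad\mbox{on }\partial\Omega .
\end{eqnarray}
We assume one of the conditions

\smallskip
{\bf (H1)} $f$ is nonincreasing;

{\bf (H2)} $g(t)=t$, and $f(t)/t$ is nonincreasing for $t>0$.

\smallskip\noindent
In either case $\{t>0:f(t)>0\}$ is empty or an interval starting at $0$. Hence there is at most one number $s_0>0$ with
\begin{equation}\label{s0}
F(s_0)=H(\lambda),\qquad f(s_0)>0 .
\end{equation}

\head{Theorem 1:} {\sl Assume (H1) or (H2). Let $\Omega\subset\R\times(-a,a)$ be an unbounded domain with $C^2$-boundary, and let $u\in C^2(\overline\Omega)$ be a solution of (\ref{eq}), (\ref{bc}) with bounded gradient. Then $s_0$ exists, and after a translation we have
\begin{equation}\label{sym}
\Omega=\{|y|<\varphi(x)\},\quad u(x,-y)=u(x,y),\quad u_y<0\ \mbox{ for }0<y\le\varphi(x),
\end{equation}
with a positive function $\varphi\in C^2(\R)$. Furthermore, one of the following holds.

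{\bf (i)} $\varphi$ is constant, $u$ does not depend on $x$, and $u(0,0)=s_0$.

{\bf (ii)} There is $\ell>0$ such that $\varphi$ and $u$ are even with respect to $x=0$ and to $x=\ell$, and hence $2\ell$-periodic. For $0<x<\ell$ we have $\varphi'>0$ and $u_x>0$, and $u(0,0)<s_0<u(\ell,0)$.

For given $g$, $f$ and $\lambda$, the number $m:=u(0,0)\in(0,s_0]$ determines $\Omega$ and $u$.}

\medskip
We call the solutions in (i) and (ii) {\sl Delaunay solutions}, and $m$ their {\sl neck value}.

\head{Remark 1:}

{\bf (a)} Nothing is assumed about the topology of $\Omega$ or its behaviour at infinity. Condition (H1) covers the torsion and capillarity equations. Condition (H2) covers $f(t)=\beta t$ and $f(t)=t-t^3$.

{\bf (b)} If $g(t)=t$ and (H2) holds, the gradient bound follows from the boundedness of $u$. For $f\equiv\beta$ and $f(t)=\beta t$, ($\beta>0$), it is automatic (Lemma 7). Thus a solution of Serrin's original problem in a planar strip lives on a disc, on a straight strip, or on a periodic domain as in (ii). By the last assertion of Theorem 1, any family whose neck values fill $(0,s_0)$ contains all the periodic solutions.

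{\bf (c)} Our results are planar, and we have not been able to prove periodicity in higher dimensions (see Remark 3). Unlike \cite{Br}, we do not allow degenerate operators. We do not prove existence, for which we refer to the papers quoted above.

\medskip
Section 2 establishes (\ref{sym}). Section 3 contains the comparison of two symmetric solutions and the proof of Theorem 1. In Section 4 we pass to domains of finite topology and prove the analogue of Theorem A (Theorem 2).

\section{Tilted moving planes}

The method of this section comes from \cite{KKS}, and it was carried over to overdetermined problems in \cite{RS}. We give the details, because we need it for (\ref{eq}) and for limits of solutions, whose boundaries might touch themselves. Conditions (H1) and (H2) are not used here.

\head{Definition 1:} {\sl Let $\Omega$ be a domain, and let $u$ be a Lipschitz function on $\R^2$ which vanishes outside $\Omega$ and solves (\ref{eq}) in $\Omega$. The pair $(\Omega,u)$ is called regular if every $P\in\partial\Omega$ has a neighbourhood in which $\Omega$ has one or two components, called sides, with the following property. Each side is bounded by a $C^2$-arc through $P$, $u$ is of class $C^2$ up to this arc, and $|\nabla u|=\lambda$ on it. A regular pair is called admissible if $\Omega$ is unbounded and lies in a horizontal strip.}

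\medskip
If $P$ has two sides, their inner normals at $P$ are opposite. The solution in Theorem 1, extended by zero, is admissible. We will prove Theorem 1 for all admissible pairs.

For $|\theta|\le\pi/4$ let $e:=(-\sin\theta,\cos\theta)$, and use the coordinates $t:=P\cdot e$ and $\sigma:=x\cos\theta+y\sin\theta$. By $P^\mu$ we denote the mirror image of $P$ in the line $\{t=\mu\}$.

\head{Definition 2:} {\sl Let $(\Omega,u)$ be admissible. A number $\mu$ is critical for $(\theta,\sigma)$ if the line with coordinate $\sigma$ contains a point $P\in\overline\Omega$ such that
$$
t(P)>\mu\ \mbox{ and }\ u(P)\ge u(P^\mu),\qquad\mbox{or}\qquad t(P)=\mu\ \mbox{ and }\ \partial_eu(P)\ge0,
$$
the last inequality holding on at least one side if $P\in\partial\Omega$. We write $\alpha(\theta,\sigma)$ for the supremum of the critical numbers, which is $-\infty$ if there are none.}

\head{Remark 2.} The set of critical triples $(\theta,\sigma,\mu)$ is closed. To see this, let the corresponding points $P_n$ converge to $P$. If $t(P)>\mu$, the first condition passes to the limit. If $t(P)=\mu$ and the second condition fails at $P$, then $P$ does not have two sides, and $\partial_eu(P)<0$. A $C^1$-extension of $u$ near $P$, negative outside $\overline\Omega$, is then strictly decreasing in all directions close to $e$. So neither condition can hold at $P_n$ for large $n$.

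Consequently $\alpha$ is upper semicontinuous, and $\alpha(\theta,\sigma)$ is critical whenever it is finite.

\head{Lemma 1:} {\sl Let $S=\{\sigma\in J\}$, where $J$ is an open interval. Assume that $u(P)\le u(P^\mu)$ whenever $P\in S$ and $t(P)>\mu\ge\mu_0$, and that $\mu_0$ is critical for some $\sigma\in J$. Then $\Omega\cap S$ has a component which is symmetric with respect to $\{t=\mu_0\}$ and on which $u$ is symmetric.}

\pf This is Serrin's argument \cite{Se}; see also \cite{Re}. The function $u$ is nonincreasing in $t$ on $S\cap\{t\ge\mu_0\}$. The difference $w(P):=u(P^{\mu_0})-u(P)$ is nonnegative in the cap $\Omega\cap S\cap\{t>\mu_0\}$, and it solves a linear elliptic equation there. If $w$ vanishes on a component of the cap, then this component, its mirror image and the points of $\Omega$ between them form the required component.

Otherwise $w>0$ in the cap. Let $P$ be as in Definition 2. If $P\in\Omega$, then $t(P)=\mu_0$, and Hopf's lemma gives $\partial_eu(P)<0$, which is not the case. If $P\in\partial\Omega$ and $t(P)>\mu_0$, then a side at $P$ is reflected into a side at $P^{\mu_0}\in\partial\Omega$. Hence $w(P)=0$ and $\nabla w(P)=0$ by (\ref{bc}), contrary to Hopf's lemma. If $P\in\partial\Omega$ and $t(P)=\mu_0$, the monotonicity of $u$ forces $\partial_eu(P)=0$. The boundary is then orthogonal to the mirror, $w$ vanishes at $P$ together with its first and second derivatives, and this contradicts Serrin's corner lemma. \eop

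\head{Lemma 2:} {\sl After a vertical translation, every admissible pair satisfies (\ref{sym}).}

\pf We claim that
\begin{equation}\label{maxalpha}
\max_{[\sigma_1,\sigma_2]}\alpha(\theta,\cdot)=\max\{\alpha(\theta,\sigma_1),\alpha(\theta,\sigma_2)\}.
\end{equation}
Suppose that the left-hand side $\mu_0$ is larger, and apply Lemma 1 with $J=(\sigma_1,\sigma_2)$. The symmetric component is bounded, while $\Omega$ is connected and unbounded. Thus the closure of the component contains a point of $\Omega$ with $\sigma=\sigma_1$ or $\sigma=\sigma_2$. Then $\mu_0$ is critical for that value of $\sigma$, a contradiction.

If $\theta>0$, then $\alpha(\theta,\sigma)\to-\infty$ as $\sigma\to+\infty$, because $\Omega$ lies in a horizontal strip. By (\ref{maxalpha}), $\alpha(\theta,\cdot)$ is nonincreasing. Likewise it is nondecreasing if $\theta<0$.

Now take $\theta=0$, and let $\mu_*$ be the supremum of those $\mu$ for which there is a point $P=(x,y)$ with $y>\mu$ and $u(P)>u(P^\mu)$. Fix $x_1\in\R$ and such a pair $\mu$, $P$. Moving $P$ slightly, we may assume $x\ne x_1$. The strict inequality persists for small $\theta$. If $\theta$ has the sign of $x-x_1$, the monotonicity of $\alpha$ gives $\alpha(\theta,x_1)\ge\mu$. Letting $\theta\to0$ we obtain $\alpha(0,x_1)\ge\mu$ from Remark 2. Hence $\alpha(0,x_1)\ge\mu_*$.

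Lemma 1, with $J=\R$, now shows that $\Omega$ and $u$ are symmetric with respect to $\{y=\alpha(0,x_1)\}$. A domain in a horizontal strip has at most one horizontal axis, so $\alpha(0,\cdot)$ is constant, say zero. No positive number is critical, and therefore $u_y<0$ on $\overline\Omega\cap\{y>0\}$, on every side. Every vertical line meets $\overline\Omega$, and so it meets $\Omega$, since $\Omega$ is connected. Property (\ref{sym}) follows from the Implicit Function Theorem. \eop

\section{Periodicity of the solution}

In this section $(\Omega_1,u)$ and $(\Omega_2,v)$ are admissible pairs for the same $g$, $f$, $\lambda$, and both satisfy (\ref{sym}). By the {\sl axis} we mean the line $\{y=0\}$. We show that a component of $\{u>v\}$ cannot stay in a compact part of $\Omega_2$, and that it cannot avoid the axis. In the plane these two facts leave no room for a double zero of $u-v$ on the axis. Nodal arguments of a related kind have been used for uniqueness in bounded planar domains \cite{HK}, \cite{DGP}.

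Let $A(\xi):=g(|\xi|)\xi/|\xi|=(A_1(\xi),A_2(\xi))$. The matrix $DA$ is smooth and positive definite. In $\Omega_1\cap\Omega_2$ the difference $w:=u-v$ satisfies
\begin{equation}\label{lin}
\operatorname{tr}\big(DA(\nabla u)D^2w\big)+b\cdot\nabla w+b_0w=0,
\end{equation}
with locally bounded $b$ and $b_0$. Under (H1) we have $b_0\le0$.

\head{Lemma 3:} {\sl No component of $\{u>v\}$ is relatively compact in $\Omega_2$.}

\pf Let $D$ be such a component. Then $\overline D\subset\Omega_1\cap\Omega_2$, and $u=v$ on $\partial D$. Under (H1) the maximum principle for (\ref{lin}) gives $u\le v$ in $D$. Under (H2) we have
$$
\operatorname{div}\Big(v^2\nabla\frac uv\Big)=uv\Big(\frac{f(v)}v-\frac{f(u)}u\Big)\ge0\quad\mbox{in }D,
$$
and again $u\le v$ in $D$. This is absurd. \eop

\head{Lemma 4:} {\sl Every component of $\{u>v\}$ meets the axis.}

\pf We take the value $s$ of the solution as an independent variable, as in the Dubreil-Jacotin transformation for water waves. On $\Pi:=\R\times[0,+\infty)$ define
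$$
Y(x,s):=\tfrac12\big|\{y:u(x,y)>s\}\big|,\qquad Z(x,s):=\tfrac12\big|\{y:v(x,y)>s\}\big| .
$$
By (\ref{sym}) these functions are continuous and bounded, and they vanish for large $s$. Where $Y>0$ we have $u(x,Y)=s$, and $Y$ is of class $C^2$. The same holds for $Z$.

Suppose that a component $D\subset\{y>0\}$ of $\{u>v\}$ misses the axis. If $Y>Z$ at $(x,s)$, then $v\le s<u$ on the segment $\{x\}\times[Z,Y)$. These segments vary continuously, and every point of $D$ lies on one of them. Hence there is a component $\widehat D$ of the relatively open set $\{Y>Z\}\subset\Pi$ all of whose segments lie in $D$. In particular $Y>Z>0$ on $\widehat D$.

On $\widehat D$ put $\xi:=\nabla u(x,Y)$ and $\zeta:=\nabla v(x,Z)$. Then $\xi_2,\zeta_2<0$ and
\begin{equation}\label{gradY}
\nabla Y=\frac{(\xi_1,-1)}{|\xi_2|},\qquad\nabla Z=\frac{(\zeta_1,-1)}{|\zeta_2|},
\end{equation}
where $\nabla$ now refers to $(x,s)$. Let $B(\xi):=(A_1(\xi),H(|\xi|))$. The derivatives with respect to the new variables $x$ and $s$ are $\partial_x-(u_x/u_y)\partial_y$ and $(1/u_y)\partial_y$. Since $\partial_yH(|\nabla u|)=\nabla u\cdot\partial_yA(\nabla u)$, equation (\ref{eq}) becomes $\operatorname{div}B(\xi)=-f(s)$. Therefore
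\begin{equation}\label{divB}
\operatorname{div}\big(B(\xi)-B(\zeta)\big)=0\quad\mbox{in }\widehat D .
\end{equation}
By (\ref{bc}), the second component of $B(\xi)-B(\zeta)$ vanishes for $s=0$.

Set $E(\xi,\zeta):=G(|\xi|)-G(|\zeta|)-A(\zeta)\cdot(\xi-\zeta)$. From $H(|\xi|)=\xi\cdot A(\xi)-G(|\xi|)$ we get
$$
\big(B(\xi)-B(\zeta)\big)\cdot(\xi_1,-1)=E(\xi,\zeta)+|\xi_2|\big(A_2(\xi)-A_2(\zeta)\big).
$$
Divide by $|\xi_2|$ and add the same identity with $\xi$ and $\zeta$ exchanged. This gives
\begin{equation}\label{mon}
\big(B(\xi)-B(\zeta)\big)\cdot\nabla(Y-Z)=\frac{E(\xi,\zeta)}{|\xi_2|}+\frac{E(\zeta,\xi)}{|\zeta_2|}\ge\kappa|\xi-\zeta|^2
\end{equation}
with a constant $\kappa>0$, because $\xi$ and $\zeta$ are bounded.

Let $W:=Y-Z$ on $\widehat D$ and $W:=0$ elsewhere; this function is continuous on $\Pi$. For $\varepsilon>0$ and $\eta\in C_0^\infty(\R)$, the function $\eta(x)^2(W-\varepsilon)_+$ has compact support in $\widehat D$. We use it as a test function in (\ref{divB}). No boundary term arises on $\{s=0\}$, so (\ref{mon}) yields
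$$
\kappa\int_{\{W>\varepsilon\}}\eta^2|\xi-\zeta|^2\,dx\,ds\le C\int_{\{W>\varepsilon\}}|\eta\eta'|\,|\xi-\zeta|\,dx\,ds .
$$
As $s$ is bounded on $\widehat D$, the Cauchy-Schwarz inequality and the limit $\varepsilon\to0$ give
$$
\int_{\widehat D}\eta^2|\xi-\zeta|^2\,dx\,ds\le C\int_\R(\eta')^2\,dx .
$$
Replace $\eta(x)$ by $\eta(x/R)$, where $\eta(0)=1$, and let $R\to\infty$. We find $\xi=\zeta$ on $\widehat D$. By (\ref{gradY}), $W$ is a positive constant on $\widehat D$. Then $\widehat D$ is open and closed in $\Pi$, which is impossible since $W=0$ for large $s$. \eop

\head{Lemma 5:} {\sl If $u=v$ and $u_x=v_x$ at a point $P$ of the axis, then $\Omega_1=\Omega_2$ and $u\equiv v$.}

\pf We apply the theorem of Hartman and Wintner \cite{HW} to (\ref{lin}), whose leading coefficients are of class $C^1$. It states that either $w$ vanishes identically in the connected set $\Omega_1\cap\Omega_2$, or $w$ is asymptotic at $P$ to a nonzero homogeneous polynomial annihilated by the leading part of the operator at $P$. In the first case $\Omega_1=\Omega_2$, and we are done.

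In the second case, note that $DA(\nabla u(P))$ is diagonal, that $w$ is even in $y$, and that $w(P)=0$, $\nabla w(P)=0$. After a stretching of the variable $y$ we thus have
$$
w=c\,r^k\cos k\vartheta+o(r^k),\qquad k\ge2,\quad c\ne0,
$$
in polar coordinates $(r,\vartheta)$ about $P$. Exchanging $u$ and $v$ if necessary, we assume $c>0$. Near $P$, then, $w$ is positive on the rays $\vartheta=0$ and $\vartheta=2\pi/k$, and negative on the rays $\vartheta=\pm\pi/k$.

By Lemma 4, the component of $\{v>u\}$ containing the initial part of the ray $\vartheta=\pi/k$ meets the axis. Hence there is a simple polygonal arc which leaves $P$ along this ray, runs in $\{v>u\}\cap\{y>0\}$, and ends at a point of the axis where $v>u$. Together with its mirror image it forms a Jordan curve $\Gamma\subset\Omega_2$ on which $w\le0$. Since $\Omega_2$ is simply connected, the interior of $\Gamma$ is relatively compact in $\Omega_2$. Near $P$ this interior is one of the two sectors bounded by the rays $\vartheta=\pm\pi/k$, and both sectors contain points with $w>0$. So $\Gamma$ encloses a component of $\{u>v\}$, contrary to Lemma 3. \eop

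\medskip
From now on we consider one admissible pair $(\Omega,u)$ satisfying (\ref{sym}), and we write $p(x):=u(x,0)$. Applying Lemma 5 to $u$ and $v(x,y)=u(2x_0-x,y)$, we obtain:
\begin{equation}\label{even}
\mbox{if }p'(x_0)=0,\mbox{ then $u$ is even with respect to }x=x_0 .
\end{equation}

\head{Lemma 6:} {\sl Let $J$ be a maximal open interval on which $p'\ne0$. Then $u_x$ has the strict sign of $p'$ on $\overline\Omega\cap(J\times\R)$, and $J$ is bounded.}

\pf For the first assertion we may assume $p'>0$. Let $0<h<|J|/2$ and $w(x,y):=u(x-h,y)-u(x+h,y)$. By (\ref{even}), $w$ vanishes on the vertical lines through the finite endpoints of $J$, and $w(x,0)<0$ for $x\in J$. A component of $\{w>0\}$ meeting $J\times\R$ would therefore miss the axis. By Lemma 4 there is none, so $u_x\ge0$ for $x\in J$.

The function $u_x$ solves a linear elliptic equation with locally bounded coefficients. Hence $u_x>0$ in $\Omega\cap(J\times\R)$. If $u_x=0$ at a boundary point with $x\in J$, the tangent there is horizontal, and differentiating $|\nabla u|^2=\lambda^2$ along it gives $u_{xy}=0$. This contradicts Hopf's lemma.

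For the second assertion we use the vector field
$$
\big(G(|\nabla u|)-F(u)+H(\lambda)\big)(0,1)-u_yA(\nabla u).
$$
It is divergence free by (\ref{eq}), and tangent to $\partial\Omega$ by (\ref{bc}). The divergence theorem in the upper half of $\Omega$ gives
\begin{equation}\label{I}
I'=H(\lambda)-F(p)+G(p'),\qquad\mbox{where }\ I(x):=\int_0^{\varphi(x)}|u_y|\,A_1(\nabla u)\,dy .
\end{equation}
The function $I$ is bounded, and on $J$ it has the sign of $p'$.

Suppose that $J$ is unbounded. After a reflection, $J$ contains a half-line $(x_1,+\infty)$, on which $p'$ may have either sign. Since $u$ is bounded and monotone in $x$ there, $u(x,y)$ converges to a function $U(y)$ as $x\to+\infty$, and
\begin{equation}\label{intI}
\int_{x_1}^\infty\big(|I|+|p'|\big)\,dx<\infty .
\end{equation}
Let $p_\infty:=U(0)$. Averaging (\ref{I}) over long intervals we get $F(p_\infty)=H(\lambda)>0$, so $p_\infty>0$. By interior estimates, the translates of $u$ converge to $U$ in $C^2$ locally in $\{U>0\}$. Thus $p''\to0$, and $g(U')'+f(U)=0$ where $U>0$. The function $U$ is maximal at $0$ and vanishes for large $|y|$. Uniqueness for this ordinary differential equation shows that $f(p_\infty)>0$.

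The positive decreasing function $q:=|p-p_\infty|$ satisfies $q'(x)^2\le2q(x)\sup_{[x,\infty)}|q''|$, by Taylor's formula. Hence $G(p')=o(q)$, and (\ref{I}) reads
$$
I'=\big(f(p_\infty)+o(1)\big)(p_\infty-p)\qquad\mbox{as }x\to+\infty .
$$
For large $x$, then, $I'$ and $I$ both have the sign of $p'$. So $|I|$ is positive and increasing, which contradicts (\ref{intI}). \eop

\medskip\noindent
{\sl Proof of Theorem 1:} Property (\ref{sym}) is Lemma 2. If $p'\equiv0$, then $u$ does not depend on $x$, by (\ref{even}). Otherwise Lemma 6 and (\ref{even}) show that, after a translation, $u$ is even with respect to $x=0$ and $x=\ell$, and $u_x>0$ in between, up to the boundary. There we also have $\varphi'=-u_x/u_y>0$.

In both cases $u$ attains its maximum, and $f(\max u)>0$ by the strong maximum principle. Hence $f>0$ on $(0,\max u]$. In the first case (\ref{I}) gives $F(p)=H(\lambda)$, that is, $p\equiv s_0$. In the second case $I(0)=I(\ell)=0$ and $I>0$ on $(0,\ell)$. So $I'(0)\ge0\ge I'(\ell)$, which means
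$$
F(p(0))\le H(\lambda)\le F(p(\ell)).
$$
Thus $s_0$ exists and $p(0)\le s_0\le p(\ell)$. The solution of $g(U')'+f(U)=0$, $U(0)=s_0$, $U'(0)=0$ satisfies $H(U')+F(U)=H(\lambda)$. It therefore reaches zero with $|U'|=\lambda$, and defines an admissible pair. Comparing $u$ with it, we see from Lemma 5 that $p(0)\ne s_0$ and $p(\ell)\ne s_0$.

Finally, two solutions with the same neck value coincide by Lemma 5, since both have $u_x(0,0)=0$. \eop

\head{Remark 3.} For an axially symmetric solution in $\R^N$, $N\ge3$, the equation contains the term $(N-2)u_r/r$. The transformed equation then depends on $Y$ itself, and (\ref{divB}) fails. This is the obstacle to an extension of Theorem 1.

\section{Domains of finite topology}

From now on $g(t)=t$. We say that a $C^2$-domain $\Omega\subset\R^2$ has {\sl finite topology} if $\overline\Omega$ is the union of a compact set and finitely many disjoint {\sl ends}. An end $E$ is a properly embedded copy of $[0,1]\times[0,+\infty)$ which meets $\partial\Omega$ exactly in its two unbounded sides. We write $u_E$ for the function which equals $u$ on $E$ and zero elsewhere. We will use the following result of \cite{RS}.

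\head{Theorem B.} {\sl Let $f$ be Lipschitz with $f(t)\ge\beta t$ for some $\beta>0$, and let (\ref{eq}), (\ref{bc}) have a solution in a domain $\Omega$ of finite topology. Then every end stays at bounded distance from a half-line, and the number of ends is not one. If there are two ends, $\Omega$ lies in a strip.}

\head{Theorem 2:} {\sl Let $\Omega\subset\R^2$ have finite topology, and let $u\in C^2(\overline\Omega)$ solve $-\Delta u=f(u)$, $u>0$ in $\Omega$, together with (\ref{bc}). Assume one of the following:

{\bf (a)} $f$ is a positive constant;

{\bf (b)} $f(t)=\beta t$ with $\beta>0$;

{\bf (c)} $f(t)/t$ is nonincreasing, $u$ is bounded, and $f(\sup u)>0$.

\noindent
If $\Omega$ has two ends, then $u$ is a Delaunay solution, up to a rigid motion. In general, for every end $E$ there are a Delaunay solution $v$ and Cartesian coordinates such that $E$ lies in a half-strip $\{x>0,\ |y|<a\}$ and
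\begin{equation}\label{asym}
\lim_{X\to+\infty}\ \inf_{\tau\in\R}\ \sup_{|x-X|\le R,\ y\in\R}|u_E(x,y)-v(x-\tau,y)|=0\qquad\forall R>0 .
\end{equation}
The boundary curves converge in the same sense in $C^2$.}

\medskip
Unlike \cite{KKS}, we do not obtain a rate of convergence, or convergence of the phase $\tau$. We prepare the proof with four lemmas.

\head{Lemma 7:} {\sl Let $u$ solve (\ref{eq}), (\ref{bc}) in any $C^2$-domain, with $g(t)=t$. Assume (a), or (b), or that (H2) holds and $u$ is bounded. Then $u$ and $\nabla u$ are bounded.}

\pf Let $d=d(P)$ be the distance to $\partial\Omega$, and $\mathcal B$ the disc of radius $d$ about $P$. In case (a), comparison with the torsion function of $\mathcal B$ at a point of $\partial\mathcal B\cap\partial\Omega$ gives $fd/2\le\lambda$. In case (b) the first Dirichlet eigenvalue of $\mathcal B$ is at least $\beta$. So $d$ is bounded in these two cases.

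In all cases $-Cu\le f(u)\le C(1+u)$. Fix $d_0$, let $d\le d_0$, and let $\mathcal B'$ be the concentric disc of radius $d/2$. Harnack's inequality gives $u(P)\le C(\inf_{\mathcal B'}u+d^2)$, and Hopf's barrier in $\mathcal B\setminus\mathcal B'$ gives $\inf_{\mathcal B'}u\le C\lambda d$. Thus $u\le Cd$ where $d\le d_0$. The interior gradient estimate completes the proof. \eop

\medskip
The next lemma is the compactness argument of \cite{RRS}.

\head{Lemma 8:} {\sl Let $u_n\ge0$ be locally uniformly bounded functions with a common Lipschitz constant, defined on discs which exhaust $\R^2$. Suppose that the sets $\Omega_n=\{u_n>0\}$ have $C^2$-boundaries of uniformly bounded curvature, and that $u_n$ solves $-\Delta u_n=f_n(u_n)$ and (\ref{bc}), where the $f_n$ are uniformly Lipschitz and converge to $f_\infty$. Then a subsequence converges locally uniformly to a function $u_\infty$. Each component of $\{u_\infty>0\}$ gives a regular pair for $f_\infty$. Locally, the boundary arcs of $\Omega_n$ correspond one-to-one to the arcs bounding the sides of these components, and arcs and solutions converge in $C^2$.}

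\pf We work in a fixed compact set. There, $\Omega_n$ contains a tangent disc of fixed radius at every boundary point. Otherwise, by the curvature bound, two boundary arcs would face each other across $\Omega_n$ at a distance $\delta_n\to0$. After dilation by $1/\delta_n$ they bound a channel converging to a strip, in which the rescaled solution is bounded and its Laplacian tends to zero. A barrier then gives $|\nabla u_n|\to0$ at the boundary point, contrary to (\ref{bc}).

Hence $W^{2,q}$-estimates give uniform $C^{1,\gamma}$-bounds up to each arc. The partial hodograph transformation \cite{KN} and Schauder estimates for the resulting oblique problem give uniform $C^{2,\gamma}$-bounds for the solutions and the arcs. The assertion follows from the Arzel\`a-Ascoli theorem. At most two of the tangent discs can be disjoint at one point, so a limit point has at most two sides. \eop

\medskip
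We will use the stress tensor
$$
T:=\Big(\frac{\lambda^2+|\nabla u|^2}2-F(u)\Big)\mathrm{Id}-\nabla u\otimes\nabla u .
$$
It is symmetric and divergence free, and $T\nu=0$ on $\partial\Omega$, where $\nu$ is the normal.

\head{Lemma 9:} {\sl Under the assumptions of Theorem 2, the curvature of $\partial\Omega$ is bounded on every end $E$.}

\pf Since $E$ is simply connected and $\operatorname{div}T=0$, there is a map $\Psi:E\to\R^2$ with
$$
D\Psi=(\operatorname{tr}T)\,\mathrm{Id}-T=\nabla u\otimes\nabla u+\Big(\frac{\lambda^2-|\nabla u|^2}2-F(u)\Big)\mathrm{Id}.
$$
Because $T\nu=0$, the map $\Psi$ is constant on each of the two boundary curves. Let $\Psi_0$ be the difference of the two constants.

Suppose that the curvature $k$ satisfies $|k(Q_n)|\to\infty$. Let $P_n$ maximize $(1-|P-Q_n|)|k(P)|$ on these curves, and put $\varepsilon_n:=1/|k(P_n)|$. By Lemma 7, the functions $u_E(P_n+\varepsilon_n\,\cdot)/\varepsilon_n$ satisfy the assumptions of Lemma 8 with $f_\infty=0$. In the limit we obtain a regular pair $(\Omega_\infty,v)$ such that $v$ is harmonic in $\Omega_\infty$ and the boundary has curvature $\pm1$ at the origin.

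The function $(|\nabla v|^2-\lambda^2)_+$, extended by zero, is bounded and subharmonic in the plane, so it vanishes. As $v$ is not affine, $|\nabla v|<\lambda$ in $\Omega_\infty$. Suppose that $\Omega_\infty$ contains an open segment of direction $e$ with both endpoints on the boundary. Along nearby arcs joining boundary points of the rescaled domains, the increment of $\Psi/\varepsilon_n$ converges to a finite vector whose $e$-component is
$$
\int\Big((\partial_ev)^2+\frac{\lambda^2-|\nabla v|^2}2\Big)\,ds>0 .
$$
But this increment is $0$ or $\pm\Psi_0/\varepsilon_n$, and so it cannot have a finite nonzero limit. Thus there is no such segment, and $\R^2\setminus\Omega_\infty$ is convex.

This convex set is unbounded, since $E\cap\partial\Omega$ contains no closed curve. Its boundary is not straight, so it is a single curve whose normal turns through an angle of at most $\pi$. Map the upper half-plane conformally onto $\Omega_\infty$, with $\infty$ corresponding to $\infty$. Then $(v_x-iv_y)/\lambda$ becomes a nonconstant inner function of $z$ which is continuous up to the real line. It is a Blaschke product times a factor $e^{i(\tau z+\tau')}$ with $\tau\ge0$. Hence its argument increases by at least $2\pi$ along the real line. This is a contradiction, because $\nabla v/\lambda$ is the inner normal on the boundary. \eop

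\medskip
For a Delaunay solution $v$ with $U(y):=v(0,y)$ and $\rho:=\varphi(0)$, we define the {\sl force}
\begin{equation}\label{force}
\mathcal F(v):=\int_{-\rho}^{\rho}T_{11}(0,y)\,dy=2\int_0^\rho\Big(\frac{\lambda^2+(U')^2}2-F(U)\Big)\,dy .
\end{equation}
It is positive, since $F(U)\le F(s_0)=\lambda^2/2$.

\head{Lemma 10:} {\sl Let $v$ and $v_n$ be Delaunay solutions with neck values $m<m_n$, and let $v_n\to v$ locally uniformly. Then $\mathcal F(v_n)>\mathcal F(v)$ for large $n$.}

\pf We first show that $U_n:=v_n(0,\cdot)\ge U$. Otherwise, by Lemma 4, a path in $\{v>v_n\}$ joins the line $\{x=0\}$ to the axis. The set $\{v>v_n\}$ is symmetric in both coordinate axes and does not contain the origin. Hence it contains a closed curve surrounding the origin. The component of $\{v_n>v\}$ containing the origin is then relatively compact in $\{v>0\}$, contrary to Lemma 3.

Let $w:=U_n-U$ and $M:=\max_{[0,\rho]}w$, so that $M>0$ and $M\to0$. We have $U''=-f(U)-v_{xx}$, $U'(0)=0$ and $U'(\rho)=-\lambda$. Therefore
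$$
\int_0^\rho\Big(\frac{(U_n')^2-(U')^2}2-F(U_n)+F(U)\Big)dy\ge\int_0^\rho\Big(\frac{(w')^2}2+v_{xx}w\Big)dy-\lambda w(\rho)-CM^2 .
$$
For $y>\rho$, as long as $U_n>0$, the integrand of $\mathcal F(v_n)$ in (\ref{force}) is at least
$$
|U_n'|\sqrt{\lambda^2-2F(U_n)}\ge|U_n'|(\lambda-CM).
$$
Its integral over this range is thus at least $\lambda w(\rho)-CM^2$. Adding the two estimates, we get
$$
\tfrac12\big(\mathcal F(v_n)-\mathcal F(v)\big)\ge\int_0^\rho\Big(\frac{(w')^2}2+v_{xx}w\Big)dy-CM^2 .
$$
Since $m<s_0$, the solution $v$ is of type (ii), and Hopf's lemma for $v_x$ gives $v_{xx}(0,y)>0$ for $0\le y<\rho$. Suppose that $\mathcal F(v_n)\le\mathcal F(v)$ along a subsequence. Then $w/M$ is bounded in $W^{1,2}(0,\rho)$, and $\int_0^\rho v_{xx}\,w/M\,dy\le CM$. A further subsequence of $w/M$ converges uniformly to a function $\bar w\ge0$ with maximum $1$ and $\int_0^\rho v_{xx}\bar w\,dy=0$. This is impossible. \eop

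\medskip\noindent
{\sl Proof of Theorem 2:} By Lemma 7, $u$ and $\nabla u$ are bounded, and (c) holds in all three cases. We replace $f(t)$ by $tf(\sup u)/\sup u$ for $t>\sup u$. Then (H2) and the assumptions of Theorem B are satisfied. The assertion about two ends follows from Theorem B and Theorem 1.

Now let $E$ be any end. By Theorem B we may assume that it lies in a half-strip $\{x>0,\ |y|<a\}$. By Lemma 9, Lemma 8 applies to the translates $u_E(\cdot+X_n,\cdot)$, $X_n\to+\infty$. A component of the positivity set of a limit is unbounded, since $E\cap\partial\Omega$ contains no closed curve. Thus it gives an admissible pair, which is a translate of a Delaunay solution by Theorem 1. Its boundary has no vertical tangent. It follows that, for large $x$, the two boundary curves of $E$ are graphs over the $x$-axis, with bounded slope, and $E$ is the region between them. Hence every limit has exactly one component.

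Let $\mathcal K$ be the set of all these limits. In the topology of locally uniform convergence it is compact and connected, and it is invariant under horizontal translations. By the properties of $T$, the integrals
$$
\int T_{11}\,dy,\qquad\int T_{12}\,dy,\qquad\int(yT_{11}-xT_{12})\,dy
$$
over the vertical sections of $E$ do not depend on $x$ for large $x$. We evaluate them on an element of $\mathcal K$ with axis $\{y=y_0\}$ and force $\mathcal F$. The first equals $\mathcal F$. The second vanishes by symmetry, and hence the third equals $y_0\mathcal F$. Since $\mathcal F>0$, all elements of $\mathcal K$ have the same force and the same axis. We may assume $y_0=0$.

The neck value $m(v)=\inf_xv(x,0)$ is upper semicontinuous on $\mathcal K$, and we claim that it is continuous. Suppose that $v_n\to v$ and $m(v_n)\to m_*<m(v)$. Translate each $v_n$ so that it has a neck at $x=0$. A subsequence converges to some $\tilde v\in\mathcal K$ with $\tilde v(0,0)=m_*<s_0$. Then $\tilde v$ is of type (ii), and $\tilde v_x$ changes sign at points of the axis away from the origin. By (\ref{even}) the periods of the $v_n$ are bounded. So $v$ is a translate of $\tilde v$, and $m(v)\le m_*$, a contradiction.

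Thus $m(\mathcal K)$ is a compact interval. If it is not a point, choose $v_n\in\mathcal K$ with necks at $x=0$, whose neck values decrease strictly to $\min m(\mathcal K)$. A subsequence converges to the Delaunay solution with this neck value. Lemma 10 then contradicts the constancy of the force on $\mathcal K$.

Hence $m$ is constant on $\mathcal K$. By the last assertion of Theorem 1, $\mathcal K$ consists of the horizontal translates of one Delaunay solution $v$. This is (\ref{asym}), and the convergence of the boundary curves follows from Lemma 8. \eop

\end{document}
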